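\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\HH}{\mathbb H}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Nm}{\mathrm N}
\newcommand{\one}{\mathbf 1}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

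\title{Local-global principles for Kleinian groups, up to reciprocity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
The density-one theorems for thin orbits allow $X^{1-\epsilon_0}$ exceptions up to $X$, while reciprocity laws are known to produce about $X^{1/2}$. We close this gap for the matrix coefficients of every geometrically finite thin subgroup of a Bianchi group that has a rank-two cusp and critical exponent close to $2$. The number of exceptions is $(c+o(1))X^{1/2}$, with main term due to reciprocity, and only $O(X^\epsilon)$ of them are squarefree. In a circle packing these coefficients are the denominators of the tangency points. The proof replaces the circle method by the larger sieve and a spectral gap for the intersection of a thin group with its Hecke conjugates.
\end{abstract}
\maketitle

\section{Introduction}

Which integers occur in an orbit of a thin group? The expected answer has long been: all large integers that pass the congruence conditions, provided the orbit grows fast enough.

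The general results are of density-one type. Bourgain and Kontorovich proved one for matrix coefficients of subgroups of $\SL_2(\mathbb Z)$ with no parabolics and critical exponent near $1$ \cite{BK10}. Zhang treated groups with parabolics and exponent above $593/594$ \cite{Zh}. For curvatures, Bourgain and Kontorovich treated Apollonian packings \cite{BK14}, and Fuchs, Stange and Zhang treated a large class of Kleinian packings \cite{FSZ}. These proofs use the circle method, and save a small power in the size of the exceptional set. Shkredov \cite{Sh} and Zhang \cite{Zh26} have recently announced a proof of Zaremba's conjecture, which concerns one particular family of semigroups.

Meanwhile the expected answer has turned out to be wrong. Haag, Kertzer, Rickards and Stange found that quadratic and quartic reciprocity exclude whole power classes from Apollonian packings \cite{HKRS}. Similar obstructions occur in other packings \cite{RS26,SSWWZ} and in semigroup orbits \cite{RS}. The question is now whether reciprocity accounts for the failures. A density-one theorem cannot decide this, since its error term is far larger than the obstructions. We answer the question, up to lower order terms, for a class of thin Kleinian groups.

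Let $K$ be an imaginary quadratic field, $\OO$ its ring of integers, and $w=|\OO^\times|$. Write $\Nm$ for the norm. Throughout, $\Gamma<\SL_2(\OO)$ is geometrically finite, contains a parabolic subgroup of rank two, and has critical exponent
\[
\delta=2-\eta,\qquad 0<\eta<10^{-11}.
\]
No Fuchsian or congruence subgroup is required. Fix nonzero $v_1,v_2\in\OO^2$ and put
\[
\cS=\{\det(v_1,\sigma v_2):\sigma\in\Gamma\}.
\]
For example, $\cS$ may be the set of values of one matrix entry. An element of $\OO$ is \emph{admissible} if it is congruent to an element of $\cS$ modulo every nonzero ideal. Let $\mathcal E(X)$ be the set of admissible $n\notin\cS$ with $0<\Nm n\le X$.

\begin{defn}
A \emph{reciprocity class} is a set $\{n\in\OO\cap u(K^\times)^e: n\equiv n'\bmod Z\}$, where $u\in K^\times$, $n'\in\OO$, $Z\ge1$ is an integer, and $e>1$ divides $w$.
\end{defn}

\begin{thm}\label{main}
There is a finite union $\cR$ of reciprocity classes, disjoint from $\cS$, such that the following hold for every $\epsilon>0$.
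\begin{enumerate}
\item $\mathcal E(X)$ is covered by $O(X^\epsilon)$ cosets of the groups $(K^\times)^p$, with $p\mid w$ prime. In particular it has $O(X^\epsilon)$ squarefree elements.
\item $\#(\mathcal E(X)\setminus\cR)=o(X^{1/2})$. Consequently $\#\mathcal E(X)=(c+o(1))X^{1/2}$ for some $c\ge0$.
\item Under the Riemann hypothesis for the Hecke $L$-functions of $K$, we have $\#(\mathcal E(X)\setminus\cR)=O(X^\epsilon)$.
\end{enumerate}
\end{thm}

Section \ref{examples} gives groups with $c>0$, and an application to tangent circles in a packing. The theorem falls short of the full conjectures in several ways. It does not show that $\mathcal E(X)\setminus\cR$ is bounded. It concerns matrix coefficients, not individual curvatures. It also needs a rank-two cusp and a large exponent, so it does not apply to the Apollonian group.

As in \cite{Zh}, the cusp fills $\cS$ with arithmetic progressions. We use only moduli of size $(\log X)^{O(1)}$, of the form $kc$. The factor $k$ is built from so few primes that we may fix $n$ modulo all of them. Modulo $c$, any sizeable set of exceptions is fairly dense, by the argument of Gallagher's larger sieve \cite{Ga}. It remains to see that, as $k$ varies, the progressions cover nearly all classes modulo $c$.

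The obstacle is that the numerators occurring with denominator $c$ might be biased towards some character modulo $c$. For the $w$-th power residue symbol this does happen. We show that any other bias would force an unexpectedly small eigenvalue on the intersection of two Hecke conjugates of $\Gamma$, twisted by a character of large order. Theorem \ref{gap} excludes such eigenvalues. We also use Linnik's large sieve argument for non-residues, the Bass--Milnor--Serre choice of primes whose residue fields have few roots of unity of small order \cite{BMS}, and Nash's method for the heat equation \cite{Na}.

\medskip\noindent{\bf Notation:} Put $u^+(t)=\sm1t01$ and $u^-(t)=\sm10t1$. The \emph{content} of a vector is the ideal generated by its coordinates. The symbols $\EE$ and $\PP$ denote uniform averages and probabilities. Implied constants may depend on everything except $X$ and the data that vary with $X$.

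\section{Integrality and reciprocity}

Conjugating in $\operatorname{GL}_2(K)$, we may assume that $\infty$ and $0$ are rank-two cusps. We then pass to an integral subgroup of finite index, and scale the vectors. This multiplies $\cS$ by a nonzero element of $\OO$, which is harmless. So we may assume that
\[
\cS=\{\det(x,y):x\in V_1,\ y\in V_2\},
\]
where $V_1,V_2\subset\OO^2$ are finite unions of nonzero $\Gamma$-orbits, and that $u^\pm(Z_0\OO)\subset\Gamma$ for an integer $Z_0\ge1$. Take $Z_0$ divisible by $6$ and by the contents of the vectors in $V_1\cup V_2$. Let $\Sigma$ be the set of primes dividing $Z_0$. Write $[\alpha]$ for the part of the ideal $(\alpha)$ prime to $\Sigma$.

\begin{lem}\label{count}
Let $0\ne v\in\OO^2$ and let $\Gamma'$ have finite index in $\Gamma$. For large $T$ we have $\#\{x\in\Gamma'v:|x|^2\le T\}\asymp T^\delta$.
\end{lem}

\begin{proof}
By \cite{LP}, there are $\asymp T^\delta$ elements $\sigma\in\Gamma'$ with $\|\sigma\|^2\le T$. The boundary point $v$ is a cusp of $\SL_2(\OO)$, so it is not a conical limit point. Hence it is an ordinary or a bounded parabolic point of $\Gamma'$. Thus, for a base point $o\in\HH=\HH^3$:
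\begin{equation}\label{bounded}
\parbox{0.8\textwidth}{if $v$ is placed at $\infty$, then $\Gamma'o$ has bounded height, and its horizontal projection is bounded modulo the stabilizer of $v$.}
\end{equation}
So every $x\in\Gamma'v$ equals $\sigma v$ with $\|\sigma\|\asymp|x|$, which gives the upper bound. Each $x$ arises from $O(T/|x|^2)$ elements with $\|\sigma\|^2\le T$. As $\delta>1$, the upper bound shows that the $x$ with $|x|^2\le\epsilon T$ account for $O(\epsilon^{\delta-1}T^\delta)$ elements. The lower bound follows.
\end{proof}

For $\alpha,\beta\in K^\times$ coprime outside $\Sigma$, let $\leg\alpha\beta$ be the $w$-th power residue symbol of $\alpha$ modulo $[\beta]$. The reciprocity law says that $\leg\alpha\beta\leg\beta\alpha^{-1}$ is a product of Hilbert symbols at $\Sigma$. It therefore depends only on the \emph{local classes} of $\alpha$ and $\beta$, meaning their images in $\prod_{\fp\in\Sigma}K_\fp^\times/(K_\fp^\times)^w$. For $x=(a,m)$ put $\langle x\rangle=\leg am$.

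Kubota's theorem \cite{Ku,BMS} states that $\kappa\sm abcd=\leg ca$, taken to be $1$ if $c=0$, is a homomorphism on the principal congruence subgroup of any sufficiently divisible level $q$.

\begin{lem}\label{kubota}
Let $x=(a,m)\in\OO^2$ have nonzero coordinates, coprime outside $\Sigma$. Then $\langle\sigma x\rangle=\langle x\rangle$ for all $\sigma$ in a subgroup of finite index in $\SL_2(\OO)$.
\end{lem}

\begin{proof}
Let $\Delta_0=\operatorname{diag}(1/a,q/m)$. For $\sigma$ in a deep congruence subgroup, $\sigma x=(a\alpha,m\beta)$ with $\alpha,\beta\equiv1$ modulo a high power of $qZ_0am$. The first column of $\Delta_0\sigma\Delta_0^{-1}u^-(q)$ is $(\alpha,q\beta)$. By reciprocity,
\[
\langle\sigma x\rangle=\langle x\rangle\leg\alpha\beta=\langle x\rangle\leg{q\beta}\alpha=\langle x\rangle\,\kappa(\Delta_0\sigma\Delta_0^{-1}).\qedhere
\]
\end{proof}

\section{Families of arithmetic progressions}

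Every nonzero $n_0\in\cS$ can be written as $\det(x_0,y_0)$, with $x_0=(a_0,m_0)\in V_1$ and $y_0=(b_0,c_0)\in V_2$, in such a way that $[m_0c_0]$ is prime to $n_0$ and all four coordinates have valuation at most $B_0$ at each $\fp\in\Sigma$. Here $B_0$ is independent of $n_0$. To see this, apply $u^+(Z_0j)u^-(Z_0i)$ to both vectors of any representation, and choose $i,j$ by the Chinese remainder theorem. At a prime dividing $[n_0]$ there is only one condition, since the vectors are proportional there.

Fix a power $Z$ of $Z_0$ which is divisible by $Z_0\prod_\Sigma\fp^{2B_0}$, and so large that the residue modulo $Z$ determines the local class of any element with valuations at most $B_0$. Let $\Gamma_1$ be the subgroup of $\Gamma$ congruent to the identity modulo $Z$. It is torsion-free. On the vectors congruent to $x_0$ or to $y_0$ modulo $Z$, the groups $u^\pm(Z\OO)$ preserve $\langle\cdot\rangle$, by reciprocity.

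\begin{lem}\label{prog}
Let $x=(a,m)\in V_1$ and $y=(b,c)\in V_2$ be congruent to $x_0,y_0$ modulo $Z$, with $[m]$ and $[c]$ coprime. If
\[
n\equiv n_0\bmod Z,\qquad n\equiv ac\bmod[m],\qquad n\equiv-bm\bmod[c],
\]
then $n\in\cS$.
\end{lem}

\begin{proof}
We have $n\equiv\det(x,y)\bmod Z_0mc$, and $\det(u^+(Z_0j)x,y)=\det(x,y)+Z_0jmc$.
\end{proof}

For $n\ne0$, let $e(n)$ be the largest $e\mid w$ such that $[n]$ is an $e$-th power. The \emph{type} of $n$ consists of $e=e(n)$ and the set
\[
\{n'\in\OO\cap n(K^\times)^e:n'\equiv n\bmod Z\}.
\]
There are finitely many types. Let $\cR$ be the union of those sets with $e>1$ that do not meet $\cS$. If $n$ is admissible and $e(n)=1$, then its set meets $\cS$. (The same identity shows that every element of $\cS$, even $0$, lies in an infinite progression inside $\cS$.) So every admissible $n\notin\cR$ has some $n_0\in\cS$ in the set of its type.

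Fix $B\ge3$. Call $n$ \emph{regular} if the values $\leg\alpha n$ generate the group $\mu_{w/e(n)}$ as $\alpha$ runs over the elements $\alpha\equiv1\bmod Z$ of $\OO$ that are prime to $n$ and have $\Nm\alpha\le(\log X)^B$. Note that $\leg\cdot n$ has order exactly $w/e(n)$, and that $\leg\alpha n=\leg n\alpha$ for these $\alpha$.

\begin{thm}\label{regular}
There is $\gamma>0$ such that, for every $B$, the set $\mathcal E(X)\setminus\cR$ has $O\big(\exp((\log X)^{1-\gamma/5})\big)$ regular elements.
\end{thm}

We will use the large sieve for $\OO$ \cite{Hu}, in its additive form and in the form
\begin{equation}\label{ls}
\sum_{\Nm\fq\le Q}\ \sum_{\chi\bmod\fq\text{ primitive}}\Big|\sum_{\Nm\alpha\le T}c_\alpha\chi(\alpha)\Big|^2\ll(Q^2+T)\sum_\alpha|c_\alpha|^2 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} assuming Theorem \ref{regular}]
Put $Y=(\log X)^B$. Let $n$ be irregular and write $[n]=\mathfrak n^{e(n)}$. For some prime $p\mid w$, the $p$-th power residue symbol modulo $\mathfrak n$ is nontrivial but equals $1$ at all the $\alpha$ above. Let $\chi\bmod\fq$ be the primitive character inducing it. As $n$ has $O(\log X)$ prime factors, $\chi$ has mean at least $1/2$ in modulus over the prime elements $\alpha\equiv1\bmod Z$ with $Y/2\le\Nm\alpha\le Y$. Under the Riemann hypothesis this is impossible, which proves (3).

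Apply \eqref{ls} to the $j$-th power of this mean, with $j=\lceil2\log Q/\log Y\rceil$. For $Q\le X$, the number of such $\chi$ with $\Nm\fq\le Q$ is at most
\[
(O(j\log Y))^j\ll Q^{3/B}\log(QY).
\]
Each $\chi$ determines $\mathfrak n$ modulo $p$-th powers, and so confines $n$ to $O(1)$ cosets of $(K^\times)^p$. Each coset has $O(1)$ squarefree elements. Since $B$ is arbitrary, (1) follows.

Each $\chi$ accounts for $O((X/\Nm\fq)^{1/2})$ values of $n$. By the Siegel--Walfisz theorem for $K$ \cite{Mi}, $\Nm\fq\ge(\log Y)^{10}$. Summing with $B=12$ gives $o(X^{1/2})$ irregular $n$, which is the first claim of (2). In particular, almost all elements of a class modulo $Z$ that meets $\cS$ lie in $\cS$, so the whole class is admissible. Finally, counting lattice points shows that a reciprocity class has $c'X^{1/e}+o(X^{1/e})$ elements of norm at most $X$. This gives the second claim.
\end{proof}

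\section{Setup of the sieve}\label{setup}

Theorem \ref{gap} below provides constants $J_0\ge3$ and $\beta>0$ depending only on $\Gamma_1$. Put $\gamma=\min(\beta/6,10^{-11})$.

Let $M$ be a multiple of $72\,Z\,J_0!\operatorname{disc}K$. There is a ray class $\mathfrak c$ modulo $M$ whose primes $\fl$ satisfy $\gcd(\Nm\fl-1,M)=w$. To find it, take a split rational prime that is $3$ modulo $4$ and is not $1$ modulo any odd prime dividing $M$. This is possible if $\operatorname{disc}K$ is divisible by $8$ or by a prime $\ge5$. For $\mathbb Q(i)$ use the residue $5$ modulo $8$ instead, and for $\mathbb Q(\sqrt{-3})$ use $4$ modulo $9$. Then $(\Nm\fl-1)/w$ has no prime factor up to $J_0$.

Let $r$ be a multiple of $w$ and of the order of $\mathfrak c$, sufficiently large in terms of $B$ and $\gamma$. The growing parameters are
\[
\boxed{\begin{gathered}
L=(\log X)^{1+\gamma/4},\qquad D=L^r,\qquad P=D^{1000},\\
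A=D^{10^{-4}},\qquad R=A^{1/1000},\qquad U=P^{\gamma/100},\qquad Q_0=U^{1/100}.
\end{gathered}}
\]
A power of $L$ with exponent depending only on $B$ and $\gamma$ is an arbitrarily small power of $P$. Call $\alpha$ \emph{rough} if $[\alpha]$ has no prime factor of norm below $Q_0$.

\subsection*{Sorting the exceptions}
For each type that meets $\cS$, fix $n_0,x_0,y_0$. To a regular $n\in\mathcal E(X)\setminus\cR$ we attach its type and two further data.

The first is a set $\mathcal G$ of $w/e(n)$ elements $g\equiv m_0\bmod Z$, with $[g]$ prime to $n$, such that the symbols $\leg ng$ fill a coset of $\mu_{w/e(n)}$. The prime ideal theorem gives one such element of norm $O(\log^2X)$, and regularity gives the others. Their product $G$ has $\Nm G\le L^{O(B)}$.

For the second, divide the $\asymp L/\log L$ primes of $\mathfrak c$ with norm in $[L,2L]$ into blocks of size $\asymp L^{1-\gamma/2}$. Choose a block in which at most half of the primes divide $nG$.

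Sort the $n$ by these data, and by their residues modulo $G$ and modulo every prime of the block. There are $O(P^{-1}\exp((\log X)^{1-\gamma/5}))$ classes. So Theorem \ref{regular} follows if each class has fewer than $P$ elements. \emph{Suppose from now on that a class $E$ has $|E|\ge P$, and fix $n_1\in E$.}

\subsection*{The multipliers}
In the block choose disjoint sets $\cP_1,\dots,\cP_r$ of at least $L^{1-\gamma}$ primes each, none dividing $n_1G$, such that $\leg{n_1}\fl$ is constant on their union $\cP$. Choose $\fl_i\in\cP_i$ independently, and let $k\equiv1\bmod M$ generate $\fl_1\cdots\fl_r$. Then $\Nm k\asymp D$ and
\begin{equation}\label{div}
\PP(\fd\mid k)\ll D^\gamma/\Nm\fd,\qquad \sum_\fd\PP(\fd\mid k)=2^r .
\end{equation}
Call a character \emph{wild} if its order has no prime factor up to $J_0$. Every character modulo $k$ is uniquely $\psi\chi$, with $\psi$ wild and $\chi^w=1$.

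\subsection*{The vectors}
By Lemmata \ref{count} and \ref{kubota}, there are $\gg R^{1.97}$ vectors $x\in\Gamma_1x_0$ with $\langle x\rangle=\langle x_0\rangle$ and $|x|^2\le R^{0.99}$. Apply $u^-(Zi)$ to make the second coordinate prime to $[G]$ and to $\cP$. Then apply $u^+(Zi')$ to make the first coordinate $1$ modulo $[G]$. Since $|\cP|=o(L)$, we can take $i,i'$ of norm $L^{O(B)}$. Discard the $O(R^{1.9})$ vectors whose second coordinate has norm below $R^{0.9}$. We are left with at least $R^{1.96}$ vectors $x'=(a',m)$ with $|x'|^2\le R$.

Choose such an $x'$ at random, and $j\in\OO$ at random with $\Nm j\le J:=A/(R\,\Nm G)$. Put
\[
x=(a,m)=(a'+ZGmj,\ m).
\]
Then $x\in\Gamma_1x_0$, $\langle x\rangle=\langle x_0\rangle$, $a\equiv1\bmod[G]$ and $0<\Nm a\ll A$. Moreover,
\begin{equation}\label{atom}
\text{each value of $x$ has probability }O\big(R^{1/6}/(AR)\big).
\end{equation}

\subsection*{The count}
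For $g\in\mathcal G$ define
\[
\rho(x,k)=\Nm[a]\cdot\one\{gk\equiv m\bmod[a]\},\qquad F_k(\theta)=\EE_x\,\rho(x,k)\theta(a),
\]
where $\theta$ is a character modulo $k$. The dependence on $g$ is suppressed. Put
\[
\omega_k(c)=\EE_x\,\rho(x,k)\varphi(k)\one\{ac\equiv n_1\bmod k\}=\sum_\theta F_k(\theta)\theta(c/n_1).
\]
Let $\omega_k^\flat$ be the part of this sum with $\theta^w=1$, and $\omega_k^\sharp$ the rest. Then $\omega_k^\flat\ge0$, because it is an average of $\omega_k$ over $w$-th powers. For $z=(z_1,c)$ with $c$ prime to $k$, put
\[
I_k(z)=\#\{b\bmod Zc:(b,c)\in\Gamma_1y_0,\ kb\equiv z_1\bmod c\}\ll1,
\]
and put $I_k(z)=0$ otherwise. Let $H_g(z)=\EE_k\,\omega_k(c)I_k(z)$, and define $H_g^\flat$ and $H_g^\sharp$ likewise.

Let $\mathcal D$ be the set of rough $c\equiv c_0\bmod Z$ with $c\equiv n_1\bmod[G]$ and $\Nm c\le P$. Define
\[
h_g(z)=\varphi([c])\,\PP_{n\in E}(n\equiv-gz_1\bmod[c]),\qquad
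\mathcal T=\sum_{g\in\mathcal G}\sum_{c\in\mathcal D}\sum_{z_1\bmod c}h_g(z)H_g(z)=\mathcal T^\flat+\mathcal T^\sharp .
\]

\begin{thm}\label{major}
$\mathcal T^\flat\gg P^{\delta-\gamma/5}$.
\end{thm}

\begin{thm}\label{minor}
$\mathcal T^\sharp\ll P^{\delta-2\gamma/5}$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{regular}]
For large $X$ we have $\mathcal T>0$. So there are $g,k,x$, a vector $(b,c)\in\Gamma_1y_0$ with $c\in\mathcal D$, and $n\in E$, such that
\[
gk\equiv m\bmod[a],\qquad n\equiv ac\bmod k,\qquad n\equiv-gkb\bmod[c].
\]
Also $gk\equiv m\bmod Z$, so $gk\equiv m\bmod Z_0a$ and $(a,gk)\in V_1$. Finally $n\equiv ac\bmod[g]$ by construction. Lemma \ref{prog} gives $n\in\cS$, a contradiction.
\end{proof}

\section{Preliminary lemmata}

The spectral gap enters through the next proposition, which is proved in Section \ref{spectral}. Let $k,k'$ be independent multipliers. For a function $W$ on the units modulo $(k)\cap(k')$, let $\|W\|$ be the mean of $|W|$.

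\begin{prop}\label{corr}
There is a function $\phi\ge0$ on $\OO^2\setminus0$, with $\phi(z)\gg P^{2-2\delta}/\log P$ for $|z|^2\ll P$, such that
\[
T(k,k';W):=\sum_z\phi(z)I_k(z)I_{k'}(z)W(z_2)\ll P^{3\eta}\|W\|.
\]
Outside a set of \emph{bad} pairs $(k,k')$ of probability $O(D^{-1/5})$, we have $T\ll_\epsilon P^\epsilon\|W\|$ for all $W$, and $T\ll P^{-\gamma}\|W\|$ whenever $W$ is a combination of characters of order greater than $J_0$.
\end{prop}

The next lemma is the larger sieve.

\begin{lem}\label{larger}
Let $\pi_c=\PP_{n,n'\in E}(n\equiv n'\bmod[c])$. Then $\sum_{c\in\mathcal D}\pi_c\ll P^{\gamma/100}$.
\end{lem}

\begin{proof}
The pairs $n=n'$ contribute $O(P/|E|)=O(1)$. A nonzero difference has $O(\log X)$ prime factors, and $[c]$ has at most $10^4/\gamma$, counted with multiplicity. So each other pair is counted $O(L^{10^4/\gamma})$ times.
\end{proof}

Fix a prime $\fl_0\in\mathfrak c$. Let $\ell_\fl$ and $\ell_0$ be the generators of $\fl\fl_0^{-1}$ and $\fl_0^r$ that are $1$ modulo $M$, so that $k=\ell_0\prod_i\ell_{\fl_i}$. Call a nontrivial primitive character $\chi$, of conductor prime to $\Nm\fl_0$, \emph{exceptional} if $|\EE_{\fl\in\cP_i}\chi(\ell_\fl)|>L^{-1/1000}$ for some $i$.

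Call an ideal $\fq$ with $Q_0\le\Nm\fq\le P$ \emph{forbidden} in either of two cases: it divides the conductor of an exceptional character, and that conductor has norm at most $(\Nm\fq)^2$; or it is a prime dividing at least a proportion $\gamma/10^5$ of the elements of $E$.

\begin{lem}\label{sieve}
There are $O(Q^{1/100})$ forbidden ideals of norm at most $Q$. Let $\alpha_0,\alpha_1\in\OO$ be coprime outside $\Sigma$, with $\alpha_0\notin\alpha_1\OO$, and let $U\le T\le A$. Then for a proportion $\gg1/\log P$ of the $j$ with $\Nm j\le T$, the element $\alpha_0+\alpha_1j$ is rough and has no forbidden divisor of norm at most $T^{90}$.
\end{lem}

\begin{proof}
Apply \eqref{ls} to the power $\lceil2\log Q/\log L\rceil$ of $\EE_\fl\chi(\Nm\fl_0\cdot\ell_\fl)$. This shows that $O(LQ^{2\gamma+1/250})$ exceptional characters have conductor of norm at most $Q\le P^2$. The divisor bound now gives the first claim, since there are $O(\log X)$ forbidden ideals of the second kind.

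The fundamental lemma of the sieve gives a proportion $\gg1/\log P$ of rough values. Forbidden divisors of norm at most $T^{90}$ remove a proportion $\ll\sum_\fq(1/\Nm\fq+1/T)\ll Q_0^{-1/2}+T^{-1/10}$.
\end{proof}

\section{The main term}

For $c\in\mathcal D$, let $\mathcal B_c$ be the set of $b\bmod Zc$ such that $y=(b,c)$ lies in $\Gamma_1y_0$ and $\langle y\rangle=\langle y_0\rangle$. Let $\mathcal D'$ be the set of $c\in\mathcal D$ such that $[c]$ has no forbidden divisor.

\begin{lem}\label{many}
$\sum_{c\in\mathcal D'}|\mathcal B_c|\gg P^\delta U^{-16}$.
\end{lem}

\begin{proof}
There are $\gg P^\delta U^{-4}$ vectors in $\Gamma_1y_0$ with symbol $\langle y_0\rangle$ and $|y|^2\le P/U^2$. Apply $u^+(Zi)$ to make $b$ prime to $[G]$. Then apply $u^-(Zj)$, with $j$ in a class modulo $G$ that makes $c\equiv n_1\bmod[G]$. By Lemma \ref{sieve} with $T=U$, we can arrange that $|y|^2\le P$, that $c\in\mathcal D$, and that $c$ has no forbidden divisor of norm at most $U^{90}$. The map is at most $U^2$-to-one, so we obtain $\gg P^\delta U^{-6}$ vectors.

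By Lemma \ref{count}, there are $O(C^\delta)$ classes $(b\bmod Zc,c)$ with $\Nm c\asymp C$. Each contains $O(P/C)$ of our vectors. So only $O(P^\delta U^{-9})$ vectors have $\Nm c\le P/U^{10}$, and the others give $\gg P^\delta U^{-16}$ classes.

It remains to remove the large forbidden divisors. Proposition \ref{corr} with $W=1$ gives $\sum_{|z|^2\ll P}|\EE_kI_k(z)|^2\ll P^{2\delta-2+\epsilon}$. Since $\sum_{z_1\bmod c}I_k(z)\ge|\mathcal B_c|$, Cauchy--Schwarz gives $\sum_{c\in\mathcal D}|\mathcal B_c|^2\ll P^{2\delta-1+\epsilon}$. Only $O(PU^{-89})$ values of $c$ have a forbidden divisor of norm above $U^{90}$. They carry $O(P^{\delta+\epsilon}U^{-44})$ classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{major}]
Writing out the definitions,
\[
\mathcal T^\flat=\sum_g\sum_{c\in\mathcal D}\sum_b\EE_x\EE_n\EE_k\,\rho(x,k)\,\varphi([c])\one\{n\equiv-gkb\bmod[c]\}\prod_{i=1}^r\sum_{\nu\bmod w}\leg{ac/n_1}{\fl_i}^\nu .
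\]
All terms are nonnegative. So we may replace $\Nm[a]$ by $\varphi([a])$ in $\rho$, and impose three restrictions.
\begin{itemize}
\item We take $c\in\mathcal D'$ and $b\in\mathcal B_c$.
\item We take $n$ prime to $[c]$. This keeps at least $9/10$ of $E$.
\item We take $a$ rough, with $[a]$ prime to $c$, free of forbidden divisors, and divisible by some prime exactly once. This has probability $\gg1/\log P$, by Lemma \ref{sieve} with $T=J$. Indeed, a common factor with $[c]$ has probability $O(1/Q_0)$, and only $O(A^{1/2})$ values of $a$ have $[a]$ squarefull.
\end{itemize}
No character modulo $[ac]$ is then induced by an exceptional one, since the larger of the two parts of its conductor would be forbidden. The character $\xi=\leg\cdot{ac}$ has order $w$. By reciprocity, $\leg{ac/n_1}\fl=\vartheta\,\xi(\ell_\fl)$ with $\vartheta\in\mu_w$ independent of $\fl\in\cP$. Also $\xi(\ell_0)=\leg{ac}{\fl_0}^r=1$.

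Define $k_1$ modulo $[ac]$ by $k_1\equiv m/g\bmod[a]$ and $k_1\equiv-n/(gb)\bmod[c]$. The average over $k$ is
\[
\sum_{\chi\bmod[ac]}\chi(\ell_0/k_1)\prod_{i=1}^r\ \sum_{\nu\bmod w}\vartheta^\nu\,\EE_{\fl\in\cP_i}(\chi\xi^\nu)(\ell_\fl).
\]
If $\chi$ is not a power of $\xi$, the product is $O(D^{-1/1000})$. By Parseval and Lemma \ref{larger}, these $\chi$ contribute in total
\[
\ll AD^{-1/1000}\sum_c\sum_{\chi\bmod[c]}|\EE_n\chi(n)|\,\Big|\sum_{b\in\mathcal B_c}\chi(b)\Big|
\ll AD^{-1/1000}P^{3/2}\sum_c\pi_c^{1/2}\ll P^{\delta-\gamma}.
\]
Since $w\mid r$, the powers of $\xi$ contribute $w\,\one\{\xi(k_1)=1\}+o(1)$ to the average over $k$. By Lemma \ref{many}, it now suffices to show that $\xi(k_1)=1$ for some $g\in\mathcal G$.

Using reciprocity and $ac\equiv n\bmod[g]$, we find
\[
\xi(k_1)=\leg ma\leg{-n}c\leg bc^{-1}\leg g{ac}^{-1}=C\leg nc\leg ng^{-1}.
\]
Here $C$ depends only on $\langle x\rangle$, $\langle y\rangle$ and the local classes of $a,m,c,g$. These are the same as for $x=x_0$, $y=y_0$, $g=m_0$. For those values and $n=n_0$, the product of four symbols equals $1$. Hence $C=\leg{n_0}{m_0}\leg{n_0}{c_0}^{-1}$.

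Put $e=e(n)$. As $[n]$ is an $e$-th power, $\leg nc^{w/e}$ is a product of Hilbert symbols of order $e$ at $\Sigma$. As $n/n_0\in(K^\times)^e$, it equals $\leg{n_0}{c_0}^{w/e}$. In the same way $\leg ng^{w/e}=\leg{n_0}{m_0}^{w/e}$. So $\xi(k_1)\in\mu_{w/e}$. As $g$ runs over $\mathcal G$, it takes every value in that group.
\end{proof}

\section{The error term}

Fix $g$. Put $B_k=F_k(1)$. For wild $\psi$ put $F_k^*(\psi)=\max_{\chi^w=1}|F_k(\psi\chi)|$. Let
\[
N_{k,k'}=\sum_{\substack{\psi\bmod(k,k')\\ \psi\ne1\text{ wild}}}F_k^*(\psi)F_{k'}^*(\psi).
\]

\begin{lem}\label{var}
We have $\EE B_k^2\ll D^{2\gamma}$. If $\Nm\fd\le R$ and $\psi\ne1$ is a wild character modulo $\fd$, then
\[
\EE\big(F_k^*(\psi)^2\ \big|\ \fd\text{ divides }k\big)\ll D^\gamma R^{-1/2}.
\]
\end{lem}

\begin{proof}
Fix a divisor $\ff$ of $k$ with $\Nm\ff\le D^{9/10}$, and a character $\theta$ modulo $\ff$. Expand $\rho(x,k)=\sum_{\fq\mid[a]}\sum_\varepsilon\varepsilon(gk-m)$, where $\varepsilon$ runs over the primitive additive characters modulo $\fq$. Only $\fq$ prime to $g\ff$ contribute to $F_k(\theta)$. Extend the average over $k$ to all elements of $\ff$ of norm $O(D)$, at a cost $O(D^\gamma)$. Since $A^2\le D/\Nm\ff$, the additive large sieve gives
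\[
\EE\big(|F_k(\theta)|^2\ \big|\ \ff\text{ divides }k\big)\ll D^\gamma\sum_\fq\sum_\varepsilon\big|\EE_x\,\theta(a)\one_{\fq\mid a}\,\varepsilon(-m)\big|^2 .
\]
If $\Nm\fq>4R$, distinct values of $m$ are incongruent modulo $\fq$. By Parseval and \eqref{atom}, such $\fq$ contribute
\[
\ll\sum_{\Nm\fq\ll A}\Nm\fq\cdot R\,\Big(\frac{R^{1/6}}{R\,\Nm\fq}\Big)^2\ll R^{-1/2}
\]
to the double sum. The remaining $\fq$ contribute at most
\begin{equation}\label{smallq}
\sum_{\Nm\fq\le4R}\Nm\fq\ \EE_{x'}\big|\EE_j\,\theta(a)\one_{\fq\mid a}\big|^2 .
\end{equation}
For $\ff=(1)$ this is $O(\log R)$, which proves the first claim.

For the second, fix exponents $\nu_i$ modulo $w$ and let $\chi=\prod_i\leg\cdot{\fl_i}^{\nu_i}$. Where $\rho\ne0$, we have $\leg ak=\leg ka=\leg ma\leg ga^{-1}$. This is constant, because $\langle x\rangle$ is fixed and $a\equiv1\bmod[g]$. So we may add a constant to all the $\nu_i$. We may therefore assume that $\nu_i=0$ for at least a sixth of the indices not involved in $\fd$.

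Let $\ff_1$ be the product of the $\fl_i\nmid\fd$ with $\nu_i\ne0$, and put $\ff=\fd\ff_1$. Then $\Nm\ff\le D^{9/10}$, and $\theta=\psi\chi$ is a nonprincipal character modulo $\ff$. It suffices to show that $|\EE_j\theta(a)\one_{\fq\mid a}|^2\ll R^{-10}$ on average over $\ff_1$. Note that $J\ge R^{998}$, and that the common difference $ZGm$ is prime to $\cP$.

If $\ff_1$ has at most $20\log R/\log L$ prime factors, we use that $\theta(a)\one_{\fq\mid a}$ has mean zero over $j\bmod\ff\fq$. Its average is then $O((\Nm(\ff\fq)/J)^{1/2})$, which is enough.

Otherwise, choose a set of indices in $\ff_1$ whose primes have a product $\ff_2$ of norm between $R^{19}$ and $R^{20}$, and fix the other primes. There are at least $R^{18}$ values of $\ff_2$. The corresponding factors of $\chi$ are distinct primitive characters. As functions of $j$, they have mutual inner products $O((R^{40}/J)^{1/2})$. The remaining factor of $\theta(a)\one_{\fq\mid a}$ is bounded and independent of $\ff_2$. Bessel's inequality for almost orthogonal vectors gives the required bound.
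\end{proof}

\begin{lem}\label{shared}
$\EE N_{k,k'}\ll D^{3\gamma}R^{-1/2}$.
\end{lem}

\begin{proof}
Sort the $\psi$ by their conductor $\fd$. By Cauchy--Schwarz and \eqref{div},
\[
\EE N_{k,k'}\ll D^\gamma\,\EE_k\sum_{\fd\mid k,\ \fd\ne(1)}\frac1{\Nm\fd}\sum_{\psi\text{ of conductor }\fd}F_k^*(\psi)^2 .
\]
Lemma \ref{var} handles $\Nm\fd\le R$. For larger $\fd$, choose $\fd_0\mid\fd$ with $R/2L\le\Nm\fd_0\le R$. Congruence modulo $\fd$ implies congruence modulo $\fd_0$, and $\rho\ge0$. So orthogonality gives, for each $\chi$,
\[
\frac1{\varphi(\fd)}\sum_{\theta\bmod\fd}|F_k(\theta\chi)|^2\le\frac1{\varphi(\fd_0)}\sum_{\theta\bmod\fd_0}|F_k(\theta)|^2 .
\]
On the right, the $\theta$ with $\theta^w=1$ contribute $O(B_k^2L/R)$. Lemma \ref{var} applies to the others.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minor}]
Let $W=\omega_k^\sharp\,\omega_{k'}^\sharp$. Since $|\omega_k^\sharp|\le\omega_k+\omega_k^\flat$, orthogonality gives $\|W\|\ll B_kB_{k'}+N_{k,k'}$. The part of $W$ spanned by characters of order dividing $w$ comes from pairs of characters with the same nontrivial wild part. It is therefore $O(N_{k,k'})$. All other characters in $W$ have order greater than $J_0$. By Proposition \ref{corr},
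\[
\sum_z\phi(z)|H_g^\sharp(z)|^2=\EE\,T(k,k';W)\ll\EE\Big(P^{-\gamma}B_kB_{k'}+P^{3\eta}N_{k,k'}+P^{3\eta}\one_{\rm bad}B_kB_{k'}\Big).
\]
We have $R^{1/2}\ge P^{3\eta+\gamma}$. So Lemmata \ref{var} and \ref{shared}, with Cauchy--Schwarz for the last term, bound this by $O(P^{-\gamma}D^{3\gamma})$. Hence
\[
\sum_{|z|^2\ll P}|H_g^\sharp(z)|^2\ll P^{2\delta-2-0.9\gamma}.
\]
By Lemma \ref{larger}, $\sum_c\sum_{z_1}h_g(z)^2\ll P^2\sum_c\pi_c\ll P^{2+\gamma/100}$. Choose representatives with $|z_1|\ll|c|$ and apply Cauchy--Schwarz.
\end{proof}

\section{Spectral gap for Hecke intersections}\label{spectral}

Write points of $\HH$ as $\zeta=(\zeta_1,h)$, with volume $d\zeta_1\,dh/h^3$. Let $\Delta\ge0$ be the Laplacian, and put
\[
s=2\delta-2,\qquad\lambda=s(2-s)\le4\eta .
\]
The number $s$ is the expected dimension of the intersection of two copies of the limit set.

Let $k,k'\in\OO$ be squarefree, with $\fd=(k,k')$ and $\fq=(k)\cap(k')$, and let $\Nm\fq$ be large. Put $M_k=\operatorname{diag}(k,1)$ and $\mathfrak S=\SL_2(\OO)/\Gamma_1$. Let $\Gamma^0(\fq)$ consist of the $\sigma\in\SL_2(\OO)$ with $\sigma_{12}\in\fq$. Define
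\[
\Omega=\Gamma^0(\fq)\backslash\big(\HH\times\mathfrak S\times\mathfrak S\times(\OO/\fq)^\times\big),
\]
where
\[
\sigma(\zeta,\mathfrak s,\mathfrak s',\alpha)=(\sigma\zeta,\ M_k^{-1}\sigma M_k\mathfrak s,\ M_{k'}^{-1}\sigma M_{k'}\mathfrak s',\ \sigma_{22}\alpha).
\]
This is a hyperbolic manifold, possibly disconnected, on which $(\OO/\fq)^\times$ acts. Forgetting $\mathfrak s$ and $\mathfrak s'$ makes it a cover of a connected congruence manifold $\Omega_0$, of volume $V$ say. It also covers $\Gamma_1\backslash\HH$ in two ways, by $p=\mathfrak s^{-1}M_k^{-1}\zeta$ and $p'=\mathfrak s'^{-1}M_{k'}^{-1}\zeta$.

\begin{thm}\label{gap}
As $\Nm(k\fd^{-1})\to\infty$, the bottom of the spectrum of $\Delta$ on $L^2(\Omega)$ is at least $\lambda-o(1)$. There are $J_0$ and $\beta>0$, depending only on $\Gamma_1$, such that for large $\Nm(k\fd^{-1})$ the bottom is at least $\lambda+\beta$ on the functions transforming by any character of $(\OO/\fq)^\times$ of order greater than $J_0$.
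\end{thm}

We use three known results.
\begin{itemize}
\item The spectrum of $\Gamma_1\backslash\HH$ begins at $\delta(2-\delta)$, and its essential spectrum begins at $1$ \cite{LP,Su84}.
\item On $\Omega_0$, the spectrum orthogonal to the constants is at least $3/4$ \cite{Sa}.
\item Let $T_n$ be the normalized Hecke operators of elements of the commensurator of $\SL_2(\OO)$ whose degrees tend to infinity. Then $\langle T_nF,F\rangle\to|\int F|^2$ for each $F\in L^2(\SL_2(\OO)\backslash\SL_2(\CC))$, with the Haar probability measure \cite{EO}.
\end{itemize}

\subsection{A Nash inequality}

\begin{lem}\label{nash}
There is a compact set $\cC\subset\Gamma_1\backslash\HH$ such that, with $\cC_\Omega=p^{-1}\cC\cap p'^{-1}\cC$, every $u\in H^1(\Omega)$ satisfies
\[
\|\nabla u\|_2^2\ge\frac12\|u\|_2^2-\frac1V\Big(\int_{\cC_\Omega}|u|\Big)^2 .
\]
Moreover $\operatorname{vol}\cC_\Omega\ll V$.
\end{lem}

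\begin{proof}
Functions on $\Gamma_1\backslash\HH$ supported outside a suitable compact set have Rayleigh quotient at least $3/4$. Choose $f_0,f_1$ with $f_0^2+f_1^2=1$ and $|\nabla f_0|^2+|\nabla f_1|^2\le1/8$, where $f_0$ equals $1$ near that set and has compact support $\cC$. Multiply $u$ by each of
\[
(f_0\circ p)(f_0\circ p'),\qquad f_1\circ p,\qquad(f_0\circ p)(f_1\circ p').
\]
The squared norms of the three pieces sum to $\|u\|_2^2$. Their energies sum to at most $\|\nabla u\|_2^2+\frac14\|u\|_2^2$.

Under a covering map, the operation $u\mapsto(\sum_{\rm fibre}|u|^2)^{1/2}$ preserves the $L^2$ norm, and increases neither the energy nor the $L^1$ norm. Push the second and third pieces down by $p$ and $p'$. This shows that they have Rayleigh quotient at least $3/4$. Push the first piece down to $\Omega_0$ and use the gap $3/4$ there. Adding the three bounds gives the inequality.

The last claim holds because $\cC$ has bounded multiplicity over $\SL_2(\OO)\backslash\HH$.
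\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
Suppose a unit vector $u$ has spectral support in $[0,\lambda-\epsilon]$. Apply Lemma \ref{nash} to $e^{-\tau\Delta}u$, and use the positivity of the heat kernel. This gives
\begin{equation}\label{return}
e^{-2(\lambda-\epsilon)\tau}\le\frac4V\Big(\int_{\cC_\Omega}e^{-\tau\Delta}|u|\Big)^2\le\frac4V\big\langle e^{-2\tau\Delta}\one_{\cC_\Omega},\one_{\cC_\Omega}\big\rangle .
\end{equation}
For $g\in\SL_2(\CC)$ let $F_g(x)=\sum_{\mathfrak s}\one_\cC(\mathfrak s^{-1}xo)\one_\cC(\mathfrak s^{-1}xgo)$. These are uniformly bounded functions on $\SL_2(\OO)\backslash\SL_2(\CC)$. Summing over $\mathfrak s$ and $\mathfrak s'$, the right side of \eqref{return} is a constant times
\[
\int\mathsf p_{2\tau}(g)\langle TF_g,F_g\rangle\,dg ,
\]
where $\mathsf p$ is the heat kernel and $T$ is the normalized Hecke operator of $M_k^{-1}M_{k'}$. Its degree tends to infinity. So for fixed $\tau$ the integral tends to $\int\mathsf p_{2\tau}(g)(\int F_g)^2dg$.

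Now $\int F_g$ is a matrix coefficient of a spherical vector in $L^2(\Gamma_1\backslash\SL_2(\CC))$. Hence it is $O(e^{-\eta d})$, where $d=d(o,go)$. Its square is $O(\Xi_s(d))$, where $\Xi_s(d)=\frac{\sinh(s-1)d}{(s-1)\sinh d}$ is the spherical function with eigenvalue $\lambda$. So the limit is $O(e^{-2\lambda\tau})$. This contradicts \eqref{return} for large fixed $\tau$, and proves the first claim.

For the second, put $\beta=1/(100J_0^2)$. Let $u$ be a unit vector transforming by a character $\psi$ of order greater than $J_0$, and suppose $\|\nabla u\|_2^2\le\lambda+\beta$. By the first claim we may assume $\|\nabla|u|\|_2^2\ge\lambda-\beta$. For $0\le j<J_0$ put $u_j=|u|(u/|u|)^j$, with $u_j=0$ where $u=0$. Then
\[
\|\nabla u_j\|_2^2=\|\nabla|u|\|_2^2+j^2\big(\|\nabla u\|_2^2-\|\nabla|u|\|_2^2\big)\le\tfrac14 .
\]
The $u_j$ transform by the distinct characters $\psi^j$. So their sum $\Phi$ has $\|\Phi\|_2^2=J_0$ and $\|\nabla\Phi\|_2^2\le J_0/4$. Also $|\Phi|/|u|$ is the modulus of a Dirichlet kernel of length $J_0$. Its mean over an orbit of $(\OO/\fq)^\times$ is $O(\log J_0)$, since $\psi$ has order greater than $J_0$. Lemma \ref{nash} now gives
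\[
\frac{J_0}4\ll\frac{(\log J_0)^2}V\Big(\int_{\cC_\Omega}|u|\Big)^2\ll(\log J_0)^2 .
\]
The constant depends only on $\Gamma_1$, so this is false for large $J_0$.
\end{proof}

\subsection{Correlations on horospheres}

For $z\in\CC^2\setminus0$ put
\[
\operatorname{ht}(z,\zeta)=\frac h{|z_1-z_2\zeta_1|^2+|z_2|^2h^2}.
\]
This is invariant under $\SL_2(\CC)$, and $\operatorname{ht}(e_1,\zeta)=h$. \emph{Coordinates adapted to $z$} are obtained by moving $z$ to $e_1$. They are unique up to translation.

For $v=e_1$ and $v=y_0$, define in coordinates adapted to $v$
\[
a_v(\zeta)=\#\{\mathfrak s\in\mathfrak S:v\in\mathfrak s\Gamma_1v,\ \mathfrak s^{-1}\zeta\in\cC\}.
\]
This function is bounded and vanishes at large heights. It is periodic under $\mathfrak a^{-2}$, where $\mathfrak a$ is the content of $v$. By Lemma \ref{count}, its support at heights $\asymp h$ lies over $O(h^{-\delta})$ discs of radius $O(h)$ per period, with bounded overlap.

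Cover each disc by a nonnegative band-limited bump. For each $h\in2^{\mathbb Z}$ we obtain a bounded periodic function $A_{v,h}$ on $\CC$ which majorizes $a_v(\cdot,h')$ for $2^{-r}h\le h'\le2^rh$. It has mean $O(h^\eta)$ and frequencies $O(1/h)$, and it is zero for large $h$. Its frequencies lie in the fractional ideal $\mathfrak b$ dual to $\mathfrak a^{-2}$ under the trace. For an ideal $\mathfrak k\subset\OO$ put
\[
e_{\mathfrak k}=\sum_v\sum_h\sum_{0\ne\nu\in\mathfrak k\mathfrak b}|\widehat A_{v,h}(\nu)|^2 .
\]
By Parseval and the divisor bound, $\sum_{\mathfrak k}e_{\mathfrak k}\ll\sum_{h\ll1}h^{\eta/2}\ll1$.

From now on $k,k'$ are multipliers as in Section \ref{setup}. Call the pair \emph{bad} if $\Nm\fd>D^{1/2}$, or if $e_{\mathfrak k}>D^{-1/4}$ for $\mathfrak k=k\fd^{-1}$ or $\mathfrak k=k'\fd^{-1}$. By \eqref{div}, this has probability $O(D^{-1/5})$.

Suppose the pair is not bad. A solution of $\nu k=\nu'k'$ in $\mathfrak b$ has $\nu\in k'\fd^{-1}\mathfrak b$ and $\nu'\in k\fd^{-1}\mathfrak b$. So Fourier expansion bounds the following means over the horosphere at height $h$, for any translations $t_1,t_2$:
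\begin{equation}\label{horo}
\begin{aligned}
\operatorname{mean}\ a_v(M_k^{-1}\zeta)\,a_v(M_{k'}^{-1}\zeta)&\ll D^{-\eta}h^{2\eta}+D^{-1/4},\\
\operatorname{mean}\ a_v(M_k\zeta+t_1)\,a_v(M_{k'}\zeta+t_2)&\ll D^{\eta}h^{2\eta}+D^{-1/4}.
\end{aligned}
\end{equation}

\subsection{Proof of Proposition \ref{corr}}

\emph{The weight.} Let $G_0=\one_{[1,e]}$, as a function of the height. Its evolution under the heat flow is
\[
G_\tau(h)=\int_0^1(4\pi\tau)^{-1/2}e^{-(\log h-x-2\tau)^2/4\tau}\,dx .
\]
Put $t=\log P/(2s-2)$, so that $e^{\lambda t}\le P^{3\eta}$. Let $\mathcal F$ be a bounded fundamental domain for $\CC/\OO$, and define
\[
\phi(z)=e^{\lambda t}\int_{\mathcal F\times[1,e]}G_t(\operatorname{ht}(z,\zeta))\,d\zeta .
\]
In this integral $\operatorname{ht}(z,\zeta)\asymp|z|^{-2}$. Since $e^{-s^2t}=P^{-s}e^{-\lambda t}$, the stated lower bound for $\phi$ holds. We also have
\[
\phi(z)\ll e^{\lambda t}|z|^{-4}t^{-1/2}e^{-(\log|z|^2-2t)^2/8t}.
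\]
Summing this over the $z$ with $z_2$ in one class modulo $\fq$ gives $O(e^{\lambda t}/\Nm\fq)$. This proves $T\ll P^{3\eta}\|W\|$. Assume from now on that the pair is not bad.

\smallskip\emph{Unfolding.} Put $\mathcal V=\Gamma_1y_0$, and extend $W$ by zero. For $z_2$ prime to $k$, the number $I_k(z)$ counts the $j\bmod Zk$ with $z\in\sm kj01\mathcal V$. A pair $(j,j')$ counted by $I_k(z)I_{k'}(z)$ has $j\equiv j'\bmod\fd$. So it is uniquely $(j_0+ki,\ j_0+k'i')$, with $j_0$ in a fixed set of representatives modulo $\fq$ and $i,i'$ modulo $Z$. Note that $\sm kj01=u^+(j_0)M_ku^+(i)$.

Let $u_0$ be the push-forward to $\Omega$ of the indicator function of
\[
\{(\zeta,u^+(i),u^+(i'),1):\ 1\le h\le e,\ \ i,i'\bmod Z\}\quad\text{modulo }u^+(\fq).
\]
Let
\[
u_0'(\zeta,\mathfrak s,\mathfrak s',\alpha)=\sum_{z\in M_k\mathfrak s\mathcal V\cap M_{k'}\mathfrak s'\mathcal V}W(z_2/\alpha)\,G_0(\operatorname{ht}(z,\zeta)).
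\]
The $z$ that contribute have $z_1\in\fq$ and the same content as $y_0$. So $u_0'$ is well defined on $\Omega$, and the sum has $O(1)$ terms. Write $u_\tau$ and $u'_\tau$ for the heat evolutions, which are obtained by replacing $G_0$ with $G_\tau$. Then
\begin{equation}\label{unfold}
T(k,k';W)=e^{\lambda t}\int_\Omega u_0\,u_t' .
\end{equation}

\smallskip\emph{Masses.} Unfolding the definition of $u_0$ gives
\[
\int_{\cC_\Omega}u_\tau=\int_{\fq\backslash\HH}G_\tau(h)\,a_{e_1}(M_k^{-1}\zeta)\,a_{e_1}(M_{k'}^{-1}\zeta)\,d\zeta .
\]
Next, $\SL_2(\OO)$ is transitive on the vectors of a given content. So $\Gamma^0(\fq)$ is transitive on the $z$ occurring in $u_0'$. In coordinates adapted to $z$, the stabilizer of $z$ is $\mathfrak a^{-2}$. From these coordinates to those adapted to $M_k^{-1}z$, the map $M_k^{-1}$ acts as $\zeta\mapsto M_k\zeta+t_1$. Hence
\[
\int_{\cC_\Omega}e^{-\tau\Delta}|u_0'|\ll\Nm\fq\,\|W\|\int_{\mathfrak a^{-2}\backslash\HH}G_\tau(h)\,a_{y_0}(M_k\zeta+t_1)\,a_{y_0}(M_{k'}\zeta+t_2)\,d\zeta .
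\]
The function $h^{2\eta}$ has eigenvalue $\lambda$. Also $V\asymp(\Nm\fq)^2$ and $D^{-1/4}\le D^{-\eta}e^{-\lambda t}$. So \eqref{horo} gives, for $\tau\le t$,
\begin{equation}\label{mass}
\int_{\cC_\Omega}u_\tau\ll V^{1/2}D^{-\eta}e^{-\lambda\tau},\qquad
\int_{\cC_\Omega}e^{-\tau\Delta}|u_0'|\ll V^{1/2}D^{\eta}e^{-\lambda\tau}\|W\| .
\end{equation}

\smallskip\emph{Truncation.} The function $u_0'$ need not be square integrable. Let $u_0''$ be its restriction to the set where $p$ and $p'$ both lie within distance $8\log D$ of $o$. This set is invariant under $(\OO/\fq)^\times$ and has multiplicity $O(D^{64})$ over $\Omega_0$. Since $\sup|W|\ll D^2\|W\|$, we get $\|u_0''\|_2\ll D^{40}\|W\|$. Also $\|u_0\|_2\ll D$.

We claim that replacing $u_0'$ by $u_0''$ changes the integral in \eqref{unfold} by $O(D^{-1}\|W\|)$. Fix a point in the support of $u_0$ and a vector $z$ in the sum. Let the point be $(\zeta_*,h_*)$ in coordinates adapted to $z$. Its images under $p$ and $p'$ lie within $\frac12\log D+O(1)$ of $o$. By \eqref{bounded}, every point with $1\le h\le e$ and $|\zeta_1-\zeta_*|\le D^3$ therefore survives the truncation.

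The harmonic measure of $\{|\zeta_1-\zeta_*|>D^3\}$ is at least $1/2$ on the discarded region, and is at most $h_*^2D^{-6}$ at our point. So the heat kernel gives the discarded region mass $O(\min(h_*^2D^{-6},G_t(h_*)))$. There are $O(h_*^{-2})$ vectors $z$ for each dyadic range of $h_*\ll1$, so the sum over $z$ is $O(tD^{-6})$. Multiplying by $\sup|W|\int u_0\ll D^4\|W\|$ proves the claim.

\smallskip\emph{Conclusion.} For any square integrable solution $f_\tau$ of the heat equation, Lemma \ref{nash} gives
\[
\frac d{d\tau}\|f_\tau\|_2^2\le-\|f_\tau\|_2^2+\frac2V\Big(\int_{\cC_\Omega}|f_\tau|\Big)^2 .
\]
Integrate this up to $\tau=t/3$, using \eqref{mass}. The initial values are negligible, since $e^{-\tau/2}\le D^{-80}$. We obtain
\[
\|u_\tau\|_2\ll D^{-\eta}e^{-\lambda\tau},\qquad\|u_\tau''\|_2\ll D^\eta e^{-\lambda\tau}\|W\| .
\]
Finally, $\int u_0u_t''=\int u_\tau\,e^{-\tau\Delta}u_\tau''$. By Theorem \ref{gap}, the operator $e^{-\tau\Delta}$ has norm $O(e^{-\lambda\tau}P^\epsilon)$. If $W$ involves only characters of order greater than $J_0$, then so does $u_\tau''$, and the relevant norm is at most $e^{-(\lambda+\beta)\tau}\le e^{-\lambda\tau}P^{-\gamma}$. Inserting these bounds in \eqref{unfold} proves Proposition \ref{corr}, and with it Theorem \ref{main}.\qed

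\section{Examples}\label{examples}

\subsection{Groups satisfying the hypotheses}
Take a torsion-free subgroup of finite index in $\SL_2(\OO)$ with at least three cusps. Its first Betti number is at least three, so it has a surjection to $\mathbb Z$ that kills one cusp subgroup. The kernel has critical exponent $2$, since the cover is amenable. It is an increasing union of finitely generated subgroups containing that cusp subgroup, and their exponents tend to $2$ \cite{Su79}. They are geometrically finite, by tameness and the covering theorem \cite{Ag,Ca}, since a virtual fibre has no rank-two cusp. They have infinite index. So Theorem \ref{main} applies to infinitely many thin groups over every $K$.

\subsection{The reciprocity term occurs}
Pass to a subgroup of finite index, so that $\Gamma\subset\ker\kappa$. By strong approximation, the congruence closure of $\Gamma$ contains a principal congruence subgroup. The character $\kappa$ maps that subgroup onto $\mu_w$ \cite{BMS}. Choose $\sigma_0$ in it with $\kappa(\sigma_0)$ of order $w$, and take $v_1=\sigma_0e_1$ and $v_2=e_1$.

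Then $\cS$ is the set of lower left entries of $\sigma_0^{-1}\Gamma$, and every multiple of the level is admissible. But the first column $(a,n)$ of any such matrix has $\leg na=\kappa(\sigma_0)^{-1}$, so $n$ is not a square. Hence $c>0$ in Theorem \ref{main}(2).

\subsection{Tangent circles}
Consider a packing that contains two parallel lines $\widehat{\mathbb R}$ and $\widehat{\mathbb R}+i\tau$, as in the normalization of \cite{FSZ}. Suppose it is invariant under a group $\Gamma$ satisfying our hypotheses. The images of the two lines under $\sm abcd\in\Gamma$ are tangent at $a/c$, and their oriented curvatures are $-2\Im(\bar cd)$ and $2\Im(\bar cd)+2\tau|c|^2$. So the sum of the two curvatures is $2\tau\,\Nm c$.

Theorem \ref{main}, with $v_1=v_2=e_1$, describes the denominators $c$ of these tangency points. In particular, consider the squarefree integers $n\le X$ that are norms of admissible elements. For all but $O(X^\epsilon)$ of them, $2\tau n$ is the sum of the curvatures of two tangent circles of the packing.

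\end{document}
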